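# A combination theorem over an arbitrary hyperbolic base

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a combination theorem for families of hyperbolic spaces over a hyperbolic graph, in which adjacent fibres are glued along quasiconvex subsets. It removes the barycentre hypothesis from the Mj–Sardar theorem on metric bundles, and it applies when no quasi-isometric section exists. It also extends the Bestvina–Feighn theorem, as a necessary and sufficient condition, to complexes of hyperbolic groups whose development satisfies a linear isoperimetric inequality.

## 1. Introduction

### 1.1. Known results

Bestvina and Feighn [BF] proved that a tree of hyperbolic spaces with quasi-isometrically embedded edge spaces is hyperbolic if hallways flare. Gersten [Ge] proved the converse for graphs of groups, and Kapovich and Sardar [KSa] weakened the flaring hypothesis. For bases other than trees there are two lines of results.

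**Bundles.** Extending work of Hamenstädt [Ham], Mj and Sardar [MS, Theorem 4.3] proved that a metric (graph) bundle is hyperbolic if:

1. the base is hyperbolic;
2. the fibres are uniformly hyperbolic;
3. the barycentre maps $\partial^3F_b\to F_b$ are uniformly coarsely surjective;
4. a flaring condition holds.

Hypothesis (3) supplies the quasi-isometric sections on which their proof rests. Halder [Hal] extended the theorem to trees of metric bundles, still assuming (3). Dowdall, Durham, Leininger, Russell and Sisto [DDLRS] allow fibres that are not properly embedded, assuming that a suitable family of sections is given.

**Acylindrical complexes of groups.** Martin [Ma] treated acylindrical actions on hyperbolic CAT(0) complexes. Martin and Osajda [MO] treated weakly acylindrical actions under combinatorial curvature hypotheses.

M. Kapovich [K, Problem 90] asked for an extension of [BF] to complexes of groups. See also the introduction of [Hal].

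### 1.2. The main theorem

Graphs are simplicial, have unit edges, and need not be locally finite. Points are vertices and paths are edge paths. A path $(b_i)$ is a *$\kappa$-quasigeodesic* if $|i-j|\le\kappa\, d(b_i,b_j)+\kappa$ for all $i,j$, where $\kappa\ge1$.

Let $p:X\to B$ be a surjective simplicial map of connected graphs. The fibre $F_b=p^{-1}(b)$ has its path metric $d_b$. An edge of $X$ is *vertical* if it lies in a fibre, and *horizontal* otherwise. (In [MS] the fibres are called horizontal.) A path in $X$ *lies over* the path in $B$ traced by its horizontal edges. For an oriented edge $e=(b,b')$, let $F_e\subset F_b$ be the set of vertices with a neighbour in $F_{b'}$.

We call $p$ a **complex of hyperbolic spaces** if there are an integer $\delta\ge1$ and a nondecreasing function $f\ge1$ such that:

* **(A1)** The base and all fibres are connected and $\delta$-hyperbolic, and $d_b(x,y)\le f(d_X(x,y))$ for $x,y\in F_b$.
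* **(A2)** Each $F_e$ is nonempty and $\delta$-quasiconvex in its fibre.
* **(A3)** Each closed path of length at most $\ell$ in $B$ is, in $\pi_1(B)$, a product of at most $f(\ell)$ conjugates of projections of closed paths of length at most $f(\ell)$ in $X$.

An **admissible combing** assigns to each pair $(b,b')$ a $\kappa$-quasigeodesic $\beta(b,b')$ from $b$ to $b'$, trivial if $b=b'$, such that (enlarging $f$ if necessary):

* **(A4)** Any $x\in F_b$ and $y\in F_{b'}$ are joined by a path of length at most $f(d_X(x,y))$ lying over $\beta(b,b')$.

If $B$ is a tree, then (A3) is vacuous and (A1) implies (A4) for geodesics. We will see that admissible combings also exist automatically for bundles and for complexes of groups.

A *$k$-lift* of a path $(b_i)$ is a sequence $x_i\in F_{b_i}$ such that $x_i,x_{i+1}$ are joined by a path of length at most $k$ lying over the edge $b_ib_{i+1}$. A *$k$-hallway* is a pair $(x_i),(y_i)$ of $k$-lifts of one path. Its *widths* are $w_i=d_{b_i}(x_i,y_i)$.

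Given a family of paths in $B$, consider hallways over subpaths $(b_{-N},\dots,b_N)$ of its members. In the following three conditions $M$ and $N$ are positive integers.

* **(F)** There is $N$ such that for every $k$ there is $M$ for which every $k$-hallway with $w_0\ge M$ has $\max(w_{-N},w_N)\ge2w_0$.
* **(F′)** For every $k$ there are $M$, $N$ and $\lambda>1$ for which every $k$-hallway with $w_0\ge M$ has $\max(w_{-N},w_N)\ge\lambda w_0$.
* **(W)** For every $k$ there is $M$ such that for every $D$ there is $N$ for which every $k$-hallway with $w_0\ge M$ has $\max(w_{-N},w_N)>D$.

The first two are the flaring conditions of [BF] and [MS]. The third is a version of the uniform flaring of [KSa].

**Theorem A.** *Let $p:X\to B$ be a complex of hyperbolic spaces with an admissible combing. The following are equivalent.*

*(a) $X$ is hyperbolic.*

*(b) The combing paths satisfy* (W).

*(c) For every $\kappa'$, the $\kappa'$-quasigeodesics of $B$ satisfy* (F).

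### 1.3. Consequences

**Theorem B.** *A metric bundle or metric graph bundle with hyperbolic base and uniformly hyperbolic fibres has hyperbolic total space if and only if it satisfies the flaring condition of* [MS].

The new part is "if": hypothesis (3) is unnecessary. Example 6.1 shows that the remaining hypotheses need not give even one quasi-isometric section.

Now let a group $G$ act simplicially and cocompactly on a connected simplicial complex $Y$, with finitely generated vertex stabilisers $G_v$. Fix a finite generating set for one $G_v$ in each orbit of vertices. By conjugation, this defines the stable length $|g|_v=\lim_j|g^j|/j$ for every vertex $v$ and every $g\in G_v$. We say that $Y$ satisfies a *linear isoperimetric inequality* with constant $C_Y$ if every closed path of length $\ell$ is, in $\pi_1(Y^{(1)})$, a product of at most $C_Y\ell$ conjugates of triangle boundaries.

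**Theorem C.** *Suppose that $Y$ satisfies a linear isoperimetric inequality, that each $G_v$ is hyperbolic, and that $G_u\cap G_v$ is quasiconvex in $G_u$ whenever $u,v$ are adjacent. Put $\kappa=6C_Y+2$. Then $G$ is hyperbolic if and only if annuli flare, that is, there is $N$ such that*
$$2\,|g|_{v_0}\le\max\bigl(|g|_{v_{-N}},\,|g|_{v_N}\bigr)\tag{1.1}$$
*for every $\kappa$-quasigeodesic $(v_{-N},\dots,v_N)$ in $Y^{(1)}$ and every $g\in G$ fixing all its vertices.*

*In particular, $G$ is hyperbolic if $G_u\cap G_v$ is finite whenever $d(u,v)$ is large enough.*

This answers Kapovich's problem for developments satisfying a linear isoperimetric inequality, with no assumption of acylindricity, local curvature or finite index.

A hyperbolic complex satisfies such an inequality as soon as loops of each given length have bounded area. This holds for CAT(0) complexes with finitely many shapes, for weakly systolic complexes, and for triangulated cocompact $C'(1/6)$ complexes. So Theorem C contains the hyperbolicity conclusions of [Ma] and of [MO, Theorems B and C].

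The inequality cannot be weakened to "hyperbolic and simply connected". This is shown by the action of $\mathbb Z^2$ on the join of two lines, an example from [MO]. We do not treat the improperly embedded fibres of [DDLRS].

### 1.4. Method

We pass to an ultraproduct in which bounded fibre distances become zero and the base is not rescaled. The fibres become trees and the coarse gluings become exact. The limit is partitioned into horizontal *leaves*, which take the place of sections. A count modulo 2 shows that the space of leaves is tree-like. Together with flaring, this makes the limit hyperbolic.

We then return to $X$ by the local-to-global theorem for hyperbolicity, in the spirit of Kapovich and Kleiner [KK]. No earlier combination theorem is used. Standard facts about hyperbolic spaces can be found in [BH, III.H and III.Γ].

## 2. Hallways

This section uses only (A1) and (A2). "Uniform" means depending only on $\delta$ and $f$.

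For each oriented edge $e$, with reverse $\bar e$, choose $\psi_e:F_e\to F_{\bar e}$ sending each vertex to a neighbour. Given $x,y\in F_e$, replace each interior vertex of a fibre geodesic $[x,y]$ by a point of $F_e$ within $\delta$, and apply $\psi_e$. Consecutive images are at fibre distance at most
$$K:=f(2\delta+3).$$
Thus $\psi_e$ is $K$-Lipschitz. Since $\psi_{\bar e}\psi_e$ moves points by at most $f(2)$, the map $\psi_e$ is a uniform quasi-isometric embedding. The Morse lemma gives:

**(2.1)** If $x,y,\hat z\in F_e$ and $\hat z$ is within $\delta$ of $[x,y]$, then $\psi_e\hat z$ is uniformly close to $[\psi_ex,\psi_ey]$.

The next lemma is a form of the ladder construction of [Mi] and [MS]. Its point is that $k_0$ does not depend on $k$.

**Lemma 2.1.** *There is a uniform $k_0$ such that for all $k,m$ there is $C$ with the following property. Let $(x_i),(y_i)$, $0\le i\le m$, be a $k$-hallway, and let $I_i=[x_i,y_i]$ be fibre geodesics. Then every $z\in I_0$ at distance at least $C$ from both ends starts a $k_0$-lift $(z_i)$ with $z_i\in I_i$. These lifts can be chosen so that each map $z\mapsto z_i$ is weakly monotone.*

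*Proof.* First take $m=1$, with base edge $e$. There are $x',y'\in F_e$ within $k$ of $x_0,y_0$ whose $\psi_e$-images are within $k+f(2)$ of $x_1,y_1$.

Let $z\in I_0$ be far enough from the ends, depending on $k$. Since quadrilaterals are $2\delta$-slim, $z$ is uniformly close to some $\hat z\in F_e$ within $\delta$ of $[x',y']$. By (2.1), $\psi_e\hat z$ is uniformly close to a point of $[\psi_ex',\psi_ey']$ far from its ends. Hence it is uniformly close to a vertex $g(z)\in I_1$.

The map $g$ is a uniform quasi-isometric embedding of a subinterval of $I_0$ into $I_1$. By the Morse lemma in the line, $g$ is uniformly close to its running maximum or its running minimum. Replace $g$ by that monotone map. Then $z$ and $g(z)$ are joined over $e$ by a path of length at most a uniform $k_0$.

By (A1), the distance from $g(z)$ to the ends of $I_1$ tends to infinity with the distance from $z$ to the ends of $I_0$, at a rate depending only on $k,\delta,f$. So the construction can be iterated $m$ times. ∎

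**Lemma 2.2.** *For any family of paths,* (F), (F′) *and* (W) *are equivalent. If $X$ is hyperbolic, they hold for the $\kappa'$-quasigeodesics, for every $\kappa'$.*

*Proof.* Clearly (F) implies (F′).

Assume (F′), and take a $k$-hallway of length $2jN$ with $w_0\ge M$. Say $w_N\ge\lambda w_0$. Applying (F′) at index $N$ gives $w_{2N}\ge\lambda w_N$, because $w_0<\lambda w_N$. Continuing gives $w_{jN}\ge\lambda^jM$. This proves (W).

Assume (W). We subdivide hallways, as in [MS, §5.3]. Let $M_0$ be the constant for $k_0$, and take $N$ for $D=5M_0$. Given a $k$-hallway of length $2N$, apply Lemma 2.1 in both directions to points spaced $M_0$ apart on $I_0$. Consecutive lifts are more than $5M_0$ apart at one of the two ends. By monotonicity,
$$w_{-N}+w_N\ge5M_0\lfloor (w_0-2C)/M_0\rfloor .$$
This is at least $4w_0$ when $w_0$ is large in terms of $k$. This proves (F).

Finally, suppose $X$ is hyperbolic. The $k$-lifts of $\kappa'$-quasigeodesics are quasigeodesics of $X$ with constants depending only on $k,\kappa'$. Suppose $w_{\pm N}\le D$ and $N$ is large in terms of $D,k,\kappa'$. By the Morse lemma and slim quadrilaterals, $d_X(x_0,y_j)\le C'$ for some $j$, where $C'$ is independent of $D$. Projecting to $B$ gives $|j|\le\kappa'C'+\kappa'$. Hence $w_0\le f(C'+k\kappa'(C'+1))$, which proves (W). ∎

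To prove Theorem A it remains to show that (F) for the combing paths implies that $X$ is hyperbolic.

## 3. The limit and its leaves

### 3.1. Construction

Assume (A1)–(A3). Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. Assertions about sequences are understood to hold for $\omega$-almost every $n$. In particular, "bounded" means bounded on a set in $\omega$.

Let $\Lambda$ be the space of real sequences modulo bounded sequences. It is a totally ordered real vector space. Let $\nu>0$ be the class of the sequence $(n)$.

Let $\mathcal B$ be the ultrapower of the graph $B$. Its vertices are sequences $b=(b_n)$, with equality and adjacency holding almost everywhere. It need not be connected. Its paths are given by sequences of paths of bounded length in $B$.

For $b\in\mathcal B$, give the sequences $x_n\in F_{b_n}$ the $\Lambda$-valued distance $[(d_{b_n}(x_n,y_n))]$. Identify sequences at distance zero, and call the result $T_b$. We write $p(x)=b$ for $x\in T_b$.

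Since $\delta$ becomes zero in $\Lambda$, each $T_b$ is a $\Lambda$-tree. Explicitly, the *segment*
$$[x,y]=\{z:\ d(x,z)+d(z,y)=d(x,y)\}$$
consists of the points represented on the geodesics $[x_n,y_n]$. It is isometric to an interval of $\Lambda$, so it is infinite if $x\ne y$. Triangles are tripods.

For an edge $e=(b,b')$ of $\mathcal B$, let $T_e\subset T_b$ be the set of points represented in $F_{e_n}$. It is nonempty and convex. Nearest-point projection of $x_n$ to $F_{e_n}$ gives a point $x'\in T_e$ that lies on $[x,z]$ for every $z\in T_e$. Consequently $[x,y]\cap T_e$ is either empty or the segment $[x',y']$. In the same way, two segments intersect in a segment or not at all.

The maps $\psi_{e_n}$ induce a $K$-Lipschitz bijection $\phi_e:T_e\to T_{\bar e}$ with inverse $\phi_{\bar e}$. By (2.1), it maps segments onto segments and preserves their order.

For a path $\alpha$ in $\mathcal B$, let $\phi_\alpha$ be the partially defined composite of these maps. By induction, the domain of $\phi_\alpha$ meets each segment in a segment or not at all. The map $\phi_\alpha$ carries this intersection onto a segment, preserves its order, and multiplies its length by at most $K^{|\alpha|}$.

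Join each $x\in T_e$ to $\phi_ex$ by a *horizontal edge*. A **leaf** is a connected component of the resulting graph on $\bigsqcup_bT_b$. A sequence of paths of bounded length in $X$ defines a horizontal path, because its vertical edges collapse. Conversely, points of one leaf have representatives at bounded distance in $X$. Thus (A1) gives:

**(L1)** Every leaf meets every $T_b$ at most once.

A **route** is a finite concatenation of horizontal edges and nondegenerate segments. Segments of a route are counted with multiplicity. For a subgraph $\mathcal B_0\subset\mathcal B$, define *$\mathcal B_0$-leaves* using only the trees and horizontal edges over $\mathcal B_0$.

**Lemma 3.1 (parity).** *Let $c$ be a closed route over $\mathcal B_0$. Suppose that, as a $1$-chain modulo $2$, $p(c)$ is a sum of projections of closed horizontal paths over $\mathcal B_0$. Then all but finitely many $\mathcal B_0$-leaves meet an even number of segments of $c$. The hypothesis always holds for $\mathcal B_0=\mathcal B$.*

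*Proof.* Work in the group of $\mathbb Z/2$-valued functions on the set of $\mathcal B_0$-leaves, modulo finitely supported functions. For $x,y\in T_b$, let $\langle x,y\rangle$ be the indicator function of the leaves meeting $[x,y]$.

Choose base points $o_b\in T_b$ and put $P(x)=\langle o_b,x\rangle$. Since triangles are tripods, (L1) gives
$$\langle x,y\rangle=P(x)+P(y).$$
For an edge $e$ of $\mathcal B_0$ and $x,y\in T_e$, we have $\langle x,y\rangle=\langle\phi_ex,\phi_ey\rangle$. Hence $\chi(e)=P(x)+P(\phi_ex)$ is independent of $x\in T_e$, and $\chi(\bar e)=\chi(e)$. Summing around any closed route $c$ gives
$$\sum_{[x,y]\text{ a segment of }c}\langle x,y\rangle=\sum_{e\text{ an edge of }p(c)}\chi(e).$$
In particular, $\chi$ vanishes on projections of closed horizontal paths. By hypothesis it therefore vanishes on $p(c)$, which is the required conclusion.

For the last statement, apply (A3) to closed paths representing $p(c)$. The number and the lengths of the resulting closed paths in $X$ are bounded, so they define finitely many closed horizontal paths. The identity of chains involves boundedly many edges, so it passes to $\mathcal B$. ∎

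### 3.2. Consequences of the combing and of flaring

From here to the end of Section 5, fix an admissible combing satisfying (F), with constant $N$. For $b,b'$ in one component of $\mathcal B$, it defines a $\kappa$-quasigeodesic $\beta(b,b')$ of length at most $2\kappa\,d(b,b')$. Axiom (A4) gives:

**(L2)** If $x\in T_b$ and $y\in T_{b'}$ lie in one leaf, then $y=\phi_{\beta(b,b')}x$.

Write $\eta(x,y)$ for the corresponding horizontal path from $x$ to $y$.

Call segments $J\subset T_b$ and $J'\subset T_{b'}$ *parallel* if they meet the same leaves. By (L2), this means that $\phi_{\beta(b,b')}$ is defined on $J$ and maps it onto $J'$.

**Lemma 3.2.** *Let $c$ be a route with at most $L$ segments, where $L\ge1$. Its segments can be subdivided into finitely many pieces so that the following graph $S$ is a tree with at most $2L^2$ vertices.*

* *The vertices are the leaves through endpoints of the pieces and horizontal edges of $c$.*
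* *Each parallel class of pieces is an edge, joining the leaves through its endpoints.*

Thus $c$ traces a walk in $S$. If $c$ has no segments, $S$ is the single leaf containing $c$.

*Proof.* Let $I_1,I_2,\dots$ be the segments. Let $O_{ij}$ be the set of points of $I_i$ whose leaf meets $I_j$. By (L2), $O_{ij}=I_i\cap\phi_\beta^{-1}(I_j)$ for the appropriate combing path $\beta$. So $O_{ij}$ is empty or a segment, and $\phi_\beta$ maps it onto $O_{ji}$.

Mark the leaves through the endpoints of all nonempty $O_{ij}$, including $O_{ii}=I_i$. There are at most $2L^2$ marked leaves. Cut every $I_i$ at all marked leaves.

Suppose the interiors of two pieces $J\subset I_i$ and $J'\subset I_j$ meet a common leaf. Then $J\subset O_{ij}$ and $J'\subset O_{ji}$. The map $\phi_\beta$ preserves order and marked points, so it carries $J$ onto $J'$. Thus a leaf through the interior of a piece meets only pieces parallel to it.

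The graph $S$ is connected, and it has no loops by (L1). Suppose it contains an embedded cycle. Choose one piece for each edge of the cycle, and join consecutive pieces by horizontal paths. Each of the infinitely many leaves through the interior of the first piece meets exactly one segment of this closed route. This contradicts Lemma 3.1. ∎

**Lemma 3.3.** *Let a nondegenerate segment be transported along a combing path of length $m$, and let $w_0,\dots,w_m\in\Lambda$ be its successive lengths. Then*
$$w_i\le2K^N\,2^{-\min(i,m-i)/N}\max(w_0,w_m).$$

*Proof.* The paths of its two endpoints are represented by $k$-hallways, for some fixed $k$. Each $w_i$ is positive, so the corresponding widths exceed the threshold in (F) almost everywhere. Hence
$$2w_i\le\max(w_{i-N},w_{i+N})\qquad(N\le i\le m-N).$$
As in Lemma 2.2, doubling continues in one direction until we are within $N$ of an end. This takes at least $\lfloor\min(i,m-i)/N\rfloor$ steps. The length reached is at most $K^N\max(w_0,w_m)$. ∎

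## 4. The limit is hyperbolic

Let $\mathcal X$ be the graph with vertex set $\bigsqcup_bT_b$, all the horizontal edges, and a vertical edge between distinct points of one $T_b$ at distance at most $\nu$. From now on $d(x,y)$ denotes distance in this graph.

We regard a path in $\mathcal X$ as a route by viewing its vertical edges as segments. Every point of such a segment is within distance $1$ of both its ends.

Constants in this section, including those in $O(\cdot)$, depend only on $\delta,f,\kappa,N$.

**Lemma 4.1.** *Let $c$ be a route from $x$ to $y$ whose endpoints and segments all lie over the closed ball $\operatorname{Ball}(b,r)\subset\mathcal B$. If its segments have total length at most $K^{-6\kappa r}\nu$, then $d(x,y)\le8\kappa r+1$.*

*Proof.* Since every $T_e$ is nonempty, there is a route $c'$ from $x$ to $y$ over a geodesic of $\mathcal B$. It has at most $2r$ horizontal edges and lies over $\operatorname{Ball}(b,2r)$. Apply Lemma 3.2 to the closed route formed by $c$ and $c'$.

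For each edge of the geodesic in $S$ from the leaf of $x$ to the leaf of $y$, retain the first piece of $c'$ crossing it. The retained pieces occur in order along $c'$. Each complementary subroute of $c'$ has its endpoints in one leaf. Replace it by the path $\eta$ between them. The new route has at most $4\kappa r$ horizontal edges.

The route $c$ also crosses each edge of that geodesic in $S$. So the retained pieces are parallel to distinct pieces of $c$, at base distance at most $3r$. Their total length is therefore at most $K^{6\kappa r}K^{-6\kappa r}\nu=\nu$. Hence each maximal vertical part of the new route can be replaced by at most one edge of $\mathcal X$. ∎

**Lemma 4.2.** *Let $x,y$ lie in one leaf, and let $c$ be a path in $\mathcal X$ from $x$ to $y$ of length at most $L$, where $L\ge2$. Then every vertex $q$ of $\eta(x,y)$ is within $O(\log L)$ of $c$.*

*Proof.* Put $b=p(q)$. By the Morse lemma and [BH, III.H.1.6], there is an integer $r=O(\log L)$ such that every path in $\mathcal B$ from $p(x)$ to $p(y)$ of length at most $2\kappa L$ meets $\operatorname{Ball}(b,r)$. Choose $R\ge r$ with $R=O(\log L)$ and
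$$4L^2K^N2^{-(R-r)/N}\le K^{-6\kappa r}.\tag{4.1}$$

Subdivide $c$ by Lemma 3.2. It traces a closed walk in $S$, which we root at the leaf $\mu_0$ of $x$.

An *excursion* is a subroute that begins with a piece crossing an edge of $S$ away from the root, and ends with the next piece crossing that edge. Two excursions are nested or have disjoint interiors, as parameter intervals of $c$. The first and last pieces of an excursion $E$ are parallel. Let $\beta_E$ be the combing path between their projections. Call $E$ *far* if $\beta_E$ misses $\operatorname{Ball}(b,r)$.

In $p(c)$, replace the projection of each maximal far excursion $E$ by $\beta_E$. The resulting path has length at most $2\kappa L$, so it meets $\operatorname{Ball}(b,r)$. It does so outside the inserted paths. Hence the subdivided route $c$ has a point $z$ over $\operatorname{Ball}(b,r)$ that is interior to no far excursion.

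Let $E_1\supset\dots\supset E_s$ be the excursions having $z$ in their interior. Their first pieces trace the geodesic $\mu_0,\mu_1,\dots,\mu_s$ in $S$ from the root to the leaf of $z$. In particular $s\le2L^2$.

No $E_j$ is far. So we can transport its first piece along $\beta_{E_j}$ to a segment $J_j$ over $\operatorname{Ball}(b,r)$. The endpoints of $J_j$ lie in $\mu_{j-1}$ and $\mu_j$.

Let $t\in\{0,\dots,s\}$ be maximal such that, for every $1\le j\le t$, both ends of $\beta_{E_j}$ lie outside $\operatorname{Ball}(b,R)$. Then $\mu_t$ contains a point $z'$ of the subdivided route $c$ lying over $\operatorname{Ball}(b,R)$. Indeed, take $z'=z$ if $t=s$, and a suitable endpoint of $E_{t+1}$ otherwise.

The pieces of $c$ have length at most $\nu$. So for $j\le t$, Lemma 3.3 gives
$$|J_j|\le2K^N2^{-(R-r)/N}\nu .$$
Starting at $q$, traverse $J_1,\dots,J_t$, joining them by horizontal paths. This route ends at a point $q'\in\mu_t$ over $\operatorname{Ball}(b,r)$, where $q'=q$ if $t=0$.

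By (4.1) and Lemma 4.1, $d(q,q')\le8\kappa r+1$. By (L2), $d(q',z')\le2\kappa(r+R)$. Finally, $z'$ is within $1$ of a vertex of $c$. ∎

**Lemma 4.3.** *Let $\sigma$ be a geodesic in $\mathcal X$ from $x$ to $y$, and let $c$ be a path from $x$ to $y$ of length at most $L$, where $L\ge2$. Then $\sigma$ lies within $O(\log L)$ of $c$.*

*Proof.* Subdivide the closed route formed by $\sigma$ and $c$ using Lemma 3.2. Let $\rho=O(\log L)$ be the bound of Lemma 4.2 for paths of length at most $2L+2$. Below, "near" means within $O(\log L)$. Since $\sigma$ is geodesic, we have:

$(*)$ If $u$ is a point of the subdivided $\sigma$, then any point near both $\sigma[x,u]$ and $\sigma[u,y]$ is near $u$.

*Step 1. If $u\in\sigma$ and $w\in c$ lie in one leaf, then $u$ is near $c$.*

By Lemma 4.2, $\eta(u,w)$ lies within $\rho$ of $\sigma[x,u]\cup c[x,w]$. It also lies within $\rho$ of $\sigma[u,y]\cup c[w,y]$. By $(*)$, each of its vertices farther than $\rho+1$ from $c$ is near $u$. Therefore its first vertex within $\rho+1$ of $c$ is near $u$.

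*Step 2. Every vertex $z$ of $\sigma$ is near $c$.*

Let $\mu$ be the median in $S$ of the leaves of $x,y,z$. The routes $\sigma[x,z]$, $\sigma[z,y]$ and $c$ contain points $u,v,w$ of $\mu$, respectively. By Step 1, $u$ and $v$ are near $c$.

By Lemma 4.2, $\eta(u,v)$ lies within $\rho$ of $\sigma[u,z]\cup\sigma[z,v]$. It therefore has a vertex $q$ near both of these subpaths. By $(*)$, $q$ is near $z$.

The triangle formed by $\eta(u,v)$, $\eta(u,w)$ and $\eta(v,w)$ projects to a $\kappa$-quasigeodesic triangle in $\mathcal B$, which is $O(1)$-slim. Points of $\mu$ are at distance at most $2\kappa$ times the distance between their projections. So $q$ is near $\eta(u,w)\cup\eta(v,w)$.

By Lemma 4.2 again, $z$ is near $\sigma[x,u]\cup c\cup\sigma[v,y]$. By $(*)$, it is near $u$, $c$ or $v$. In each case it is near $c$. ∎

**Proposition 4.4.** *The components of $\mathcal X$ are uniformly hyperbolic.*

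*Proof.* We use the standard argument from the Morse lemma [BH, III.H.1.7]. Let $c$ be a path each of whose subpaths has length at most three times the distance between its ends. Let $\sigma$ be a geodesic with the same ends, and let $z\in\sigma$ maximise $D=d(z,c)$. Suppose $D\ge1$.

Take $u,v\in\sigma$ at distance $2D$ on either side of $z$, stopping at an endpoint if necessary. Join them to nearest points $u',v'$ of $c$. The path $[u,u']\cup c[u',v']\cup[v',v]$ has length at most $20D$ and stays at distance at least $D$ from $z$. Lemma 4.3 gives $D=O(\log(20D))$, so $D=O(1)$.

Consecutive vertices of $\sigma$ thus have nearby points on $c$ that are joined by subpaths of $c$ of length $O(1)$. These subpaths cover $c$. Hence $c$ also lies within $O(1)$ of $\sigma$.

Now take a geodesic triangle $xyw$, and let $w'\in[x,y]$ be nearest to $w$. The paths $[x,w']\cup[w',w]$ and $[y,w']\cup[w',w]$ satisfy the condition imposed on $c$. So $[x,y]$ lies within $O(1)$ of $[x,w]\cup[y,w]$. ∎

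## 5. Proof of Theorem A

Call a connected graph *$\ell$-simply connected* if attaching discs along all closed paths of length at most $\ell$ makes it simply connected. We use Gromov's local-to-global theorem [Gr] in the following form. A proof for arbitrary length spaces is in [C, Theorem A.1].

> For all $\Delta$ and $\ell$ there is $R$ with the following property. If a graph is $\ell$-simply connected, and every quadruple of its vertices of diameter at most $R$ satisfies Gromov's four-point inequality with constant $\Delta$, then the graph is hyperbolic.

Let $X[n]$ be obtained from $X$ by joining any two distinct vertices of one fibre at fibre distance at most $n$. Each $X[n]$ is quasi-isometric to $X$.

**Lemma 5.1.** *There is $\ell_1$ such that every $X[n]$ is $\ell_1$-simply connected.*

*Proof.* Every added edge is homotopic through triangles to a fibre geodesic, so it suffices to treat $X$. Choose $\ell_0$ such that $\delta$-hyperbolic graphs are $\ell_0$-simply connected, and put
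$$\ell_1=\max\{\ell_0,\ f(\ell_0),\ 2\delta+3+K\}.$$
Let $\hat X$ be $X$ with the corresponding discs attached. Loops in fibres are null-homotopic in $\hat X$.

By (A2), any two horizontal edges over $e$ are joined by a chain of horizontal edges over $e$ in which consecutive initial points are within fibre distance $2\delta+1$. Consecutive terminal points are then within $K$. Hence every path lying over a backtrack $e\bar e$ is homotopic in $\hat X$ to a vertical path.

It follows that $\pi_1X\to\pi_1\hat X$ factors through the surjection $p_*:\pi_1X\to\pi_1B$. By (A3), the induced surjection $\pi_1B\to\pi_1\hat X$ kills all loops of length at most $\ell_0$. These normally generate $\pi_1B$. So $\hat X$ is simply connected. ∎

Let $X_\omega$ be the ultraproduct of the graphs $X[n]$. Its graph distance is $d_\omega=\lim_\omega d_{X[n]}$. The natural surjection $x\mapsto\bar x$ from its vertices to those of $\mathcal X$ sends edges to edges or points. Conversely, vertices with equal images are within distance $1$, and vertices with adjacent images are within distance $3$. Thus
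$$d(\bar x,\bar y)\le d_\omega(x,y)\le3\,d(\bar x,\bar y)+1.$$
By Proposition 4.4, all components of $X_\omega$ satisfy the four-point inequality with one constant $\Delta$.

Take $R$ for $\Delta$ and $\ell_1$. Suppose $X$ is not hyperbolic. Then each $X[n]$ contains a quadruple of diameter at most $R$ violating the $\Delta$-inequality. Its six distances are integers in $[0,R]$, so they are constant almost everywhere. We obtain a violating quadruple in one component of $X_\omega$, a contradiction.

Hence $X$ is hyperbolic. Together with Lemma 2.2, this proves Theorem A. ∎

## 6. Proof of Theorem B

Necessity of flaring is [MS, Proposition 5.8]. We prove sufficiency. The flaring condition of [MS] is (F′) for pairs of $k$-quasi-isometric lifts of geodesics.

**Metric graph bundles.** Here (A1) holds, and $F_e=F_b$ for every edge $e$ leaving $b$. This gives (A2). Every path in $B$ lifts edge by edge from any initial point.

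A lift of a closed path of length $\ell$ can be closed by a fibre path of length at most $f(\ell)$. This gives (A3), after enlarging $f$.

Similarly, every combing by $\kappa$-quasigeodesics is admissible. Indeed, if $d_X(x,y)=\ell$, then a lift of $\beta(px,py)$ from $x$ ends within fibre distance $f(\ell+2\kappa\ell)$ of $y$.

Take a geodesic combing. Our $k$-lifts of geodesics are quasi-isometric lifts with constants depending only on $k$. So (F′) holds, and Theorem A applies.

**Metric bundles.** Let $X'\to B'$ be a metric bundle. Its fibres are uniformly properly embedded. Moreover, each point is joined by a path of uniformly bounded length to every fibre at base distance at most $1$.

Let $X\to B$ be the approximating metric graph bundle of [MS, §1.1]. The vertices of $B$ form a maximal $1$-separated subset of $B'$, and two are adjacent when they are within distance $3$. The vertices of each fibre form a net in the corresponding fibre of $X'$. These inclusions are quasi-isometries of the bases, of the total spaces, and, uniformly, of the fibres.

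For distinct vertices of $B$, choose a geodesic $\gamma$ in $B'$ joining them. Sample it at unit steps and at its endpoint. Replace the interior samples by vertices within distance $1$, and delete immediate repetitions. This gives a combing of $B$ by uniform quasigeodesics. We verify (W) for it.

Consider a $k$-hallway over a subpath $(b_{-N},\dots,b_N)$, where $b_i$ comes from the sample $\gamma(t_i)$. Then $|t_{\pm N}-t_0|\ge N-1$. Moving the two lifts a bounded distance gives two $k'$-quasi-isometric lifts of $\gamma|_{[t_{-N},t_N]}$, where $k'$ depends only on $k$. By uniform properness, their width at $t_i$ and the width $w_i$ are each bounded by a function of the other.

Let $M',N',\lambda$ be the flaring constants for $k'$. If $w_0$ exceeds a threshold depending only on $k$, then the width at $t_0$ is at least $M'$. Iterating flaring gives width at least $\lambda^{\lfloor(N-1)/N'\rfloor}M'$ at a point within $N'$ of an end. If $w_{\pm N}\le D$, uniform properness bounds this width in terms of $D$ and $k$. That is impossible for large $N$.

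So (W) holds. By Theorem A, $X$ is hyperbolic, and hence so is $X'$. ∎

**Example 6.1 (no sections).** Give $\mathbb R^4$ the metric
$$dt^2+e^{-2t}(dx^2+dy^2)+e^{-4t}(dz-x\,dy)^2.$$
This is a left-invariant metric on the solvable group underlying the complex hyperbolic plane, so it is hyperbolic. Forgetting $z$ gives a metric bundle over $\mathbb H^3$ with fibres $\mathbb R$. It flares, by the necessity statement. Thus it satisfies (1), (2) and (4).

It has no quasi-isometric section. At height $t<0$, the boundary of the unit $(x,y)$-square has length $4e^{-t}$, and its horizontal lift changes $z$ by $1$. Cut it into at most $5e^{-t}$ arcs of length at most $1$. Along each arc, a quasi-isometric section would deviate from the horizontal lift by a bounded fibre distance, that is, by at most $Ce^{2t}$ in $z$. Hence $1\le5Ce^t$, which fails as $t\to-\infty$.

## 7. Proof of Theorem C

### 7.1. The space

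Let $B=Y^{(1)}$. It is hyperbolic by the linear isoperimetric inequality [BH, III.H.2.9]. Let $V_0$ be the chosen set of vertex orbit representatives. Define a graph $X$ with vertex set $G\times V_0$, and put $p(g,v)=gv$. Its edges are as follows.

* Join $(g,v)$ to $(gs,v)$ for each chosen generator $s\ne1$ of $G_v$.
* For each orbit of edges of $Y$, choose a representative $\{v,tv'\}$ with $v,v'\in V_0$. Join $(g,v)$ to $(gt,v')$ for all $g\in G$.

Then $X$ is connected and locally finite, and its fibres are Cayley graphs of the vertex stabilisers. The action of $G$ is proper and cocompact, so $G$ is finitely generated and quasi-isometric to $X$.

There are finitely many orbits of pairs of vertices of $X$ at any given distance. This gives (A1). For $e=(u,v)$, the set $F_e$ is a union of at most two orbits of $G_u\cap G_v$. This gives (A2). Triangle boundaries lift to closed paths, of bounded length by cocompactness. This gives (A3).

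Sections 2 and 3.1 therefore apply. The main task is to construct an admissible combing.

### 7.2. Short invariant paths

**Lemma 7.1.** *Let $u\ne v$, and let $h\in G_u\cap G_v$ have infinite order. Then a nontrivial power of $h$ fixes a path from $u$ to $v$ of length at most $\kappa\,d(u,v)$.*

*Proof.* Put $\ell=d(u,v)$. Choose a path $c$ in $X$ from $x\in F_u$ to $y\in F_v$ lying over a geodesic $\gamma$. Regard $u,v,x,y$ as constant sequences, and put $x'=(h^nx)\in T_u$ and $y'=(h^ny)\in T_v$. The sequences $(c)$ and $(h^nc)$ define horizontal paths. Together with $[x,x']$ and $[y,y']$, they form a closed route.

Modulo 2, the loop $\gamma\cdot(h^n\gamma)^{-1}$ is a sum of at most $2C_Y\ell$ triangle boundaries. Each of these lifts to a closed path of bounded length. So Lemma 3.1 applies with a finite graph $\mathcal B_0$ having at most $2\ell+6C_Y\ell=\kappa\ell$ edges.

Thus all but finitely many $\mathcal B_0$-leaves meeting $[x,x']$ also meet $[y,y']$. By (L1), all but finitely many points of $[x,x']$ lie in the domain of $\phi_\alpha$ for one of the finitely many embedded paths $\alpha$ in $\mathcal B_0$ from $u$ to $v$.

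The orbit $(h^jx)_j$ is a quasigeodesic in $F_u$. So the points $z^t=(h^{\lfloor tn\rfloor}x)$, for $t\in[0,1]$, are distinct points of $[x,x']$.

Suppose $z^t$ lies in the domain of $\phi_\alpha$, where $\alpha=(\alpha_n)$. Then there are paths of bounded length in $X$ that start at $x$ and lie over $h^{-\lfloor tn\rfloor}\alpha_n$. By local finiteness, $h^{-\lfloor tn\rfloor}\alpha_n$ equals one fixed path $\gamma_t$ for almost every $n$.

There are only countably many paths in $B$. So some $t\ne t'$ have the same $\alpha$ and satisfy $\gamma_t=\gamma_{t'}$. For almost every $n$, the element $h^{\lfloor tn\rfloor-\lfloor t'n\rfloor}$ is nontrivial and fixes $\gamma_t$. ∎

We use three standard facts about subgroups of a hyperbolic group. Here $\partial H$ denotes the limit set of $H$, and $h^\pm$ are the attracting and repelling fixed points of an element $h$ of infinite order.

* Quasiconvex means finitely generated and undistorted. Intersections of two quasiconvex subgroups are quasiconvex [BH, III.Γ].
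* An infinite subgroup $H$ contains an element of infinite order, and the points $h^+$ are dense in $\partial H$. If $H$ is not virtually cyclic, the pairs $(h^+,h^-)$ are dense in $\partial H\times\partial H$ [Gr, §8.2].
* An infinite quasiconvex subgroup has finite index in the stabiliser of its limit set [KSh].

**Proposition 7.2.** *Any two vertices $u,v$ are joined by a path of length at most $\kappa\,d(u,v)$ that is fixed pointwise by a finite-index subgroup of $H=G_u\cap G_v$.*

*Proof.* This is clear if $u=v$ or $H$ is finite. It follows from Lemma 7.1 if $H$ is infinite and virtually cyclic. Assume none of these cases holds.

Let $\mathcal A$ be the set of paths from $u$ to $v$ of length at most $\kappa\,d(u,v)$. Write $H_\alpha$ for the pointwise stabiliser of a path $\alpha$.

The group $H_\alpha$ is quasiconvex in the stabiliser of the initial vertex of $\alpha$, by induction on length. Indeed, write $\alpha=e\alpha'$. Then $H_\alpha=H_e\cap H_{\alpha'}$ is quasiconvex in the stabiliser of the second vertex. Hence it is undistorted in $H_e$, and so in the stabiliser of the first vertex.

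Suppose that $H_\alpha$ has infinite index in $H$ for every $\alpha\in\mathcal A$. We take limit sets in $\partial F_u$.

*Each $\partial H_\alpha$ is nowhere dense in $\partial H$.* Otherwise it contains a nonempty open set $O\subset\partial H$, and $g^+\in O$ for some $g\in H_\alpha$. Powers of $g$ move every point of $\partial H\setminus\{g^-\}$ into $O$. So $\partial H_\alpha=\partial H$. This forces $H_\alpha$ to have finite index in $H$.

Choose nonempty open sets $U,V\subset\partial H$ with disjoint closures, and fix $x\in F_u$.

*Only finitely many $\alpha\in\mathcal A$ have $\partial H_\alpha$ meeting both $U$ and $V$.* Given such an $\alpha$, choose a $k$-lift $s=(s_i)$ of it, for some $k$. Choose $g_j,g_j'\in H_\alpha$ such that $g_js_0$ and $g'_js_0$ converge to points of $U$ and $V$ respectively.

For large $j$, the geodesic $[g_js_0,g'_js_0]$ passes within $R$ of $x$, at a point arbitrarily far from its ends. Here $R$ depends only on $U,V,x,\delta$. Apply Lemma 2.1 to the $k$-hallway $(g_js,g'_js)$. It shows that $\alpha$ has a $k_0$-lift starting within $R$ of $x$. The lengths of these lifts are bounded and $X$ is locally finite, so there are finitely many of them.

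Remove these finitely many closed nowhere dense sets $\partial H_\alpha$ from $U$. A nonempty open set $U'$ remains. Choose $h\in H$ with $h^+\in U'$ and $h^-\in V$. By Lemma 7.1, $h^\pm\in\partial H_\alpha$ for some $\alpha\in\mathcal A$. This contradicts the definition of $U'$. ∎

**Corollary 7.3.** *The map $p:X\to B$ has an admissible combing by $\kappa$-quasigeodesics.*

*Proof.* For one ordered pair $(u,v)$ in each $G$-orbit, let $\beta(u,v)=(b_i)$ be a shortest path from $u$ to $v$ that is fixed by some finite-index subgroup $H'$ of $G_u\cap G_v$.

By Proposition 7.2, $b_i$ and $b_j$ are joined by a path of length at most $\kappa\,d(b_i,b_j)$ that is fixed by a finite-index subgroup of $H'$. Minimality gives $|i-j|\le\kappa\,d(b_i,b_j)$. Define $\beta$ on the other pairs by choosing translates.

For each $(u,v)$, the paths $g^{-1}\beta(gu,gv)$, for $g\in G$, lie in one finite $(G_u\cap G_v)$-orbit. Given $x\in F_u$ and $y\in F_v$, there is a path from $x$ to $y$ over each of them. There are finitely many orbits of pairs $(x,y)$ at any given distance. Hence (A4) holds. ∎

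### 7.3. Annuli and hallways

It remains to compare (1.1) with the flaring of hallways, as is done for graphs of groups in [BF].

**Lemma 7.4.** *Let $H\le G_v$ and $x\in F_v$. There are a finite set $Q\subset H$ and a constant $C$ such that for every $h\in H$, some $a\in Q$ satisfies $|ha|_v\ge d_v(x,hx)-C$.*

*Proof.* Suppose not. Since $H$ is countable, there is a sequence $h_j\in H$ such that
$$d_v(x,h_jx)-|h_ja|_v\to\infty\qquad\text{for every }a\in H.$$
After passing to a subsequence, $h_jx\to\xi$ and $h_j^{-1}x\to\zeta$ in $\partial F_v$.

Some $a\in H$ satisfies $a^{-1}\zeta\ne\xi$. Otherwise $H$ fixes the point $\xi=\zeta$. Then $H$ is virtually infinite cyclic and fixes both its limit points. In that case $h_j$ and $h_j^{-1}$ converge to opposite limit points, which contradicts $\xi=\zeta$.

For $g_j=h_ja$, the Gromov products $(g_jx\cdot g_j^{-1}x)_x$ are therefore bounded. The standard estimate
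$$|g|_v\ge d_v(x,gx)-2(gx\cdot g^{-1}x)_x-O(\delta)$$
now contradicts the choice of $h_j$. ∎

*Proof of Theorem C.* Suppose $G$ is hyperbolic. By Lemma 2.2, the $\kappa$-quasigeodesics satisfy (F) with some constant $N$. Let $g$ fix such a path of length $2N$. If $g$ has finite order, (1.1) is trivial. Otherwise choose a lift $s$ of the path and apply (F) to the hallways $(s,g^js)$. Dividing by $j$ and letting $j\to\infty$ gives (1.1).

Conversely, assume (1.1) and fix $k$. There are finitely many $G$-orbits of $k$-lifts of paths of length $2N$. Two lifts of one path $\alpha$ that lie in the same $G$-orbit lie in the same $H_\alpha$-orbit.

So, up to translation and a bounded change of widths, every $k$-hallway over a $\kappa$-quasigeodesic of length $2N$ has the form $(s,hs)$. Here $s$ is one of finitely many lifts, of a path $\alpha$, and $h\in H_\alpha$.

Apply Lemma 7.4 to $H_\alpha$ in the middle fibre. It gives $g=ha\in H_\alpha$, with $a$ in a fixed finite set, such that
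$$|g|_{v_0}\ge w_0-C,\qquad |g|_{v_{\pm N}}\le d_{v_{\pm N}}(s_{\pm N},gs_{\pm N})\le w_{\pm N}+C.$$
The constant $C$ depends on $k$ but not on the hallway. By (1.1),
$$\max(w_{-N},w_N)\ge2w_0-3C\ge\tfrac32w_0\qquad\text{whenever }w_0\ge6C.$$
Thus (F′) holds for the $\kappa$-quasigeodesics. Lemma 2.2, Corollary 7.3 and Theorem A show that $X$, and hence $G$, is hyperbolic.

Finally, suppose that distant vertices have finite common stabiliser. For large $N$, every $g$ occurring in (1.1) has finite order, so both sides of (1.1) vanish. ∎
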